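\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Edges and extreme points of convex bodies]{The topology of edges and extreme points of three-dimensional convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Klee's problem asks which subsets of the sphere are carried onto the set of extreme points of a convex body by a homeomorphism onto its boundary. We solve this problem in $\R^3$. The solution follows from a theorem of Steinitz type for arbitrary, possibly uncountable, families of edges: a family of arcs on $\Sp$ is topologically the family of edges of a convex body if and only if two arcs meet at most in one common endpoint, and the betweenness relation of the family is closed. The body is a limit of polytopes, each obtained from the previous one by a small convex deformation that realizes a prescribed subdivision of its faces.
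\end{abstract}
\maketitle

\section{Introduction}

By Steinitz's theorem \cite{SR}, the graphs of convex polytopes in $\R^3$ are the $3$-connected planar graphs. The boundary of a general convex body $K\subset\R^3$ is more intricate. It may have uncountably many \emph{edges} (one-dimensional faces, exposed or not), short edges may converge to a part of a long one, and extreme points may accumulate at interior points of edges. In particular, the set $\ext K$ of extreme points is a $G_\delta$ set which need not be closed. The following problem goes back to Klee \cite{Klee}.

\begin{quote}
\emph{Which sets $Y\subseteq\Sp$ are carried onto $\ext K$ by a homeomorphism of $\Sp$ onto the boundary of some convex body $K$?}
\end{quote}

For closed sets the problem is easy. Collier \cite{C75} proved that a subset of a compact zero-dimensional metric space becomes $\ext K$ under some embedding of that space in some $\bd K$ exactly when it is a $G_\delta$ set with at least four points. In \cite{C76} he obtained a necessary condition in $\R^3$ by studying the family of edges. For related work see \cite{Br}, and for exposed points see \cite{CCK}. To our knowledge, no condition that is both necessary and sufficient was known for general $Y$. We find one by first characterizing the families of edges.

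\begin{defn}
Let $\LL$ be a family of arcs in $\Sp$. Let $B$ be the set of triples $(x,y,z)$ such that $x=y=z$, or the three points lie on a member of $\LL$ with $y$ weakly between $x$ and $z$. We call $\LL$ an \emph{edge system} if
\begin{itemize}
\item[(E1)] two distinct members of $\LL$ have at most one common point, and such a point is an endpoint of both;
\item[(E2)] $B$ is closed in $(\Sp)^3$.
\end{itemize}
\end{defn}

Condition (E2) is akin to Whitney's regularity condition for families of curves \cite{Wh}. Our main results are the following.

\begin{thm}\label{thm:edges}
A family $\LL$ of arcs in $\Sp$ is carried onto the family of all edges of some convex body $K\subset\R^3$ by a homeomorphism $\Sp\to\bd K$ if and only if $\LL$ is an edge system. In this case $K$ can be chosen without two-dimensional faces.
\end{thm}

\begin{thm}\label{thm:klee}
A set $Y\subseteq\Sp$ is carried onto $\ext K$ by a homeomorphism $\Sp\to\bd K$, for some convex body $K\subset\R^3$, if and only if $Y$ has at least four points and $\overline Y\setminus Y$ is covered by an edge system each arc of which meets $Y$ exactly in its two endpoints.
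\end{thm}

The idea of the proof is to exhaust $\Sp$ by finite $3$-connected graphs which never cross an arc of $\LL$, and to realize them by polytopes, each close to the previous one. These graphs contain only countably many members of $\LL$. To control the others, we equip every face with a function that is monotone along the arcs and prescribes one coordinate of the limit map. A category argument then yields a limit in which nothing collapses. The polytopes are constructed from barycentric drawings \cite{Tutte} and from Lov\'asz's correspondence between polytopes and Colin de Verdi\`ere matrices \cite{Lov}.

In Section~\ref{sec:prelim} we state the main lemma, Lemma~\ref{lem:main}, and deduce both theorems from it. Section~\ref{sec:proof} contains its proof. Special cases and open questions are discussed in Section~\ref{sec:summary}.

\section{Preliminaries and the proofs of Theorems \ref{thm:edges} and \ref{thm:klee}}\label{sec:prelim}

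Fix an edge system $\LL$. We call its members \emph{leaves}. The \emph{interior} of a leaf is the leaf without its endpoints, and $X$ is the set of points that are interior to no leaf. The complement of $X$ is the union of the compact sets $\{y:(x,y,z)\in B \text{ for some } x,z \text{ with } |x-y|,|y-z|\ge1/m\}$, so $X$ is a $G_\delta$ set.

Two points $x,z$ are \emph{aligned} if they coincide or lie on a common leaf. They then span the \emph{interval} $[x,z]=\{y:(x,y,z)\in B\}$. By (E2), the set $E$ of aligned pairs is compact, and $[x,z]$ depends continuously on $(x,z)\in E$ in the Hausdorff metric. A set is \emph{$\LL$-convex} if it contains the interval spanned by any two of its aligned points. For a compact set $S$, the union $\langle S\rangle$ of the intervals with both ends in $S$ is compact and $\LL$-convex, and $\langle S\rangle\cap X=S\cap X$.

A set is \emph{saturated} if it contains every leaf whose interior it meets. By a \emph{graph} we mean a saturated finite graph embedded in $\Sp$, with vertices in $X$. For a graph $G$, the set $G\cap X$ is closed. A graph is \emph{polyhedral} if it is simple and $3$-connected. Its faces are regarded as closed discs, and they are saturated. It is \emph{$\eps$-fine} if each face is within Hausdorff distance $\eps$ of an interval. Inclusions between graphs are inclusions of point sets.

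A continuous real function $f$ on a compact saturated set $M$ is \emph{$\delta$-monotone} if
\[
\min\{f(x),f(z)\}-\delta\le f(y)\le\max\{f(x),f(z)\}+\delta
\]
whenever $y\in[x,z]\subseteq M$. It is \emph{monotone} if this holds with $\delta=0$. Being $\delta$-monotone along a path is defined in the same way. We call $f$ \emph{tame} relative to $A\subseteq M$ if every $y\in M$ is joined to $A$ by a continuum in $M$ on which $f\le f(y)$, and by one on which $f\ge f(y)$. On a face $F$, tameness is always meant relative to $\partial F$.

\begin{defn}
A \emph{model} $\Sigma$ consists of
\begin{itemize}
\item a polyhedral graph $G$, a polytope $P\subset\R^3$, and a homeomorphism $h$ of $G$ onto the union of the edges of $P$;
\item for each face $F$ of $G$, a unit vector $\xi_F$ and a monotone, tame function $\varphi_F$ on $F$ such that $\varphi_F=\xi_F\cdot h$ on $\partial F$.
\end{itemize}
The model is \emph{$\eps$-fine} if $G$ is.
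\end{defn}

Let $P_F$ be the facet of $P$ corresponding to $F$, and put
\[
\Gamma_F(y)=\{p\in P_F:\xi_F\cdot p=\varphi_F(y)\}\quad(y\in F),\qquad \Gamma(y)=\bigcup_{F\ni y}\Gamma_F(y).
\]
The sets $\Gamma_F(y)$ are nonempty by tameness, they cover $P_F$, and $h(y)\in\Gamma_F(y)$ for $y\in\partial F$. We identify $\Gamma_F$, $\Gamma$ and continuous maps $\Sp\to\R^3$ with the corresponding compact subsets of $\Sp\times\R^3$.

A subset of $\Sp\times\R^3$ is \emph{$\eps$-subordinate} to $\Sigma$ if, for every face $F$, each of its points $(y,p)$ with $y\in F$ is at distance less than $\eps$ from $\Gamma_F$. For a continuous map $\Phi:\Sp\to\R^3$ let
\[
d(\Phi,\Sigma)=\max\{|p-\Phi(y)|:(y,p)\in\Gamma\},\qquad \MM=\{\Phi:\inf\nolimits_\Sigma d(\Phi,\Sigma)=0\}.
\]
The set $\MM$ is closed in the uniform metric, so it is a Baire space. If $\Phi'$ is $\eps$-subordinate to $\Sigma$, then $\|\Phi'-\Phi\|\le d(\Phi,\Sigma)+o(1)$ as $\eps\to0$.

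\begin{lem}\label{lem:main}
\begin{itemize}
\item[(a)] Models exist. For every model $\Sigma$ and $\eps>0$, some $\Phi\in\MM$ is $\eps$-subordinate to $\Sigma$.
\item[(b)] For every $\Phi\in\MM$ and $\eps>0$ there is an $\eps$-fine model $\Sigma$ with $d(\Phi,\Sigma)<\eps$.
\item[(c)] The maps that are injective on every leaf form a residual subset of $\MM$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
The edges of a convex body clearly satisfy (E1). Consider a nondegenerate limit of segments contained in edges. It lies in the boundary, and it misses the relative interiors of the two-dimensional faces, since these are open in the boundary. Hence it lies in an edge, and (E2) holds.

Conversely, let $\LL$ be an edge system. For $\Phi\in\MM$ put $K_\Phi=\conv\Phi(\Sp)$. Let $\MM_0$ be the open subset of $\MM$ on which $K_\Phi$ has interior points. If $\Phi$ is $\eps$-subordinate to $\Sigma$ and $v$ is a vertex of $G$, then $\Phi(v)$ is $\eps$-close to all facets containing $h(v)$. Thus $K_\Phi\to P$ as $\eps\to0$, and $\MM_0\ne\emptyset$.

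If $d(\Phi,\Sigma)\to0$, then $\bd P\to\Phi(\Sp)$. Hence $\Phi(\Sp)=\bd K_\Phi$ for $\Phi\in\MM_0$. If $y\in[x,z]\subseteq F$, then $\Gamma_F(y)$ meets every segment from $\Gamma_F(x)$ to $\Gamma_F(z)$. In the limit,
\begin{equation}\label{eq:straight}
\Phi(y)\in\conv\{\Phi(x),\Phi(z)\}\quad\text{for all }(x,y,z)\in B.
\end{equation}

Let $E_m$ be the set of pairs $(p,q)\in(\Sp)^2$ at distance at least $1/m$ from $E$. Let $O_m$ be the set of those $\Phi\in\MM_0$ for which the midpoint of $\Phi(p)$ and $\Phi(q)$ is interior to $K_\Phi$ for all $(p,q)\in E_m$. This set is open, and we show that it is dense in $\MM_0$.

Let $\Phi\in\MM_0$ be injective on every leaf, and let $\Sigma_n$ be $1/n$-fine models with $d(\Phi,\Sigma_n)\to0$. We claim that for large $n$ no facet meets both $\Gamma(p)$ and $\Gamma(q)$, for any $(p,q)\in E_m$. Otherwise, along a subsequence, the facet of a face $F_n$ meets $\Gamma(p_n)$ and $\Gamma(q_n)$, where $(p_n,q_n)\to(p,q)\in E_m$ and $F_n$ tends to an interval $J$. Distinct facets meet only in $h(G)$. So there is a point $y_n\in F_n$ which shares a face with $p_n$ and satisfies $\Gamma(y_n)\cap\Gamma(p_n)\neq\emptyset$. Any limit point $y$ of $(y_n)$ is aligned with $p$ and satisfies $\Phi(y)=\Phi(p)$. Thus $p=y\in J$. Likewise $q\in J$, a contradiction.

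For large $n$, therefore, the midpoints of pairs from $\Gamma(p)\times\Gamma(q)$, $(p,q)\in E_m$, form a compact subset of the interior of the polytope. Every map in $\MM$ that is $\eps$-subordinate to $\Sigma_n$, with $\eps$ small, lies in $O_m$. By Lemma~\ref{lem:main}, $O_m$ is dense.

Now choose $\Phi\in\bigcap_mO_m$ injective on every leaf, and put $K=K_\Phi$. If the segment from $\Phi(p)$ to $\Phi(q)$ lies in $\bd K$, then $p$ and $q$ are aligned. Hence $\Phi$ is a homeomorphism onto $\bd K$. By \eqref{eq:straight} it maps leaves onto segments. A relative interior point of a proper face of positive dimension is thus the image of an interior point $y$ of a leaf $e$. All points aligned with $y$ lie on $e$, so the face lies in $\Phi(e)$. Consequently the proper faces of positive dimension are exactly the images of the leaves, and $\ext K=\Phi(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:klee}]
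A non-extreme limit of extreme points is interior to an edge, so the condition is necessary. Conversely, suppose that it holds.

If $Y$ is closed, let $K$ be the unit ball, and let $\Phi$ be a homeomorphism of $\Sp$ such that $\Phi(Y)$ is not planar. If $Y$ is not closed, take $K$ and $\Phi$ from Theorem~\ref{thm:edges}. In both cases put $K'=\conv\Phi(\overline Y)$. The points of $\Phi(Y)$ are extreme in $K$, and hence in $K'$. Every other point of $\Phi(\overline Y)$ lies between two points of $\Phi(Y)$. Thus $\ext K'=\Phi(Y)$.

The extreme points of a planar compact convex set form a closed set, so $K'$ has interior points in both cases. Central projection from one of them maps $\bd K$ homeomorphically onto $\bd K'$ and fixes $\Phi(Y)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:main}}\label{sec:proof}

We use three lemmas, proved in Subsections \ref{sub:ext}--\ref{sub:real} and applied in Subsections \ref{sub:ab} and \ref{sub:c}. The letter $C$ denotes absolute constants. A function on the vertices of a graph with positive edge weights is \emph{harmonic} at a vertex if its value there is the weighted mean of its values at the neighbours.

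\begin{lem}[Extension]\label{lem:ext}
Let $M$ be $\Sp$ or a closed disc whose boundary is a graph, and let $A\subseteq M$ be a nonempty graph.
\begin{itemize}
\item[(a)] Let $f$ be $\delta$-monotone on $M$, let $u$ be monotone on $A$ with $|u-f|\le\rho$, and let $\eps>0$. Then $u$ extends to a monotone function on $M$ that differs from $f$ by at most $\rho+10\delta+\eps$.
\item[(b)] There is an operator $\Lambda$ on the continuous functions on $M$, nonexpansive in the uniform norm, with the following properties. The function $\Lambda f$ equals $f$ on $A$ and is tame relative to $A$. It is monotone if $f$ is. If $y$ is joined to $A$ by a continuum on which $f\le c$ (respectively $f\ge c$), then $\Lambda f(y)\le c$ (respectively $\Lambda f(y)\ge c$). In particular, $\Lambda$ fixes tame functions.
\end{itemize}
\end{lem}

\begin{lem}[Subdivision]\label{lem:sub}
Polyhedral graphs exist. Let $G$ be one, let $L\supseteq G$ be a graph which is a union of cycles, and let $\eps>0$. For each face $F$ of $G$, let $f_F$ be monotone and tame on $F$. Then there is an $\eps$-fine polyhedral graph $H\supseteq L$ with positive edge weights such that for every $F$:
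\begin{itemize}
\item[(i)] $f_F$ is $\eps$-monotone along each edge of $H$ in $F$;
\item[(ii)] the function on the vertices of $H$ in $F$ which equals $f_F$ on $\partial F$ and is harmonic elsewhere differs from $f_F$ by at most $\eps$.
\end{itemize}
\end{lem}

\begin{lem}[Realization]\label{lem:real}
Let $G,P,h$ be as in a model, and let $H\supseteq G$ be polyhedral, with positive edge weights. Let $\zeta:V(H)\to\bd P$ equal $h$ at the vertices lying on $G$, and be harmonic at the others. Then there are polytopes with graph $H$ whose vertices are arbitrarily close to the corresponding points $\zeta(v)$.
\end{lem}

\subsection{Proof of Lemma~\ref{lem:ext}}\label{sub:ext}

We begin with a duality argument of the kind used for Choquet simplices \cite{Ed}.

\begin{lem}\label{lem:soft}
Let $N,N'$ be compact metric spaces, and let $Tf=\sum_ic_i\,(f\circ p_i)$ be a finite sum, where $c_i:N'\to\R$ and $p_i:N'\to N$ are continuous. Let $\alpha\le g\le\beta$ be bounded functions on $N$, with $\alpha$ upper semicontinuous, $\beta$ lower semicontinuous, $g$ Borel and $Tg\le0$. Then for every $\eps>0$ there is a continuous $f$ with $\alpha\le f\le\beta$ and $Tf<\eps$. If $Tg=0$, we can achieve $|Tf|<\eps$.
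\end{lem}

\begin{proof}
Otherwise the Hahn--Banach theorem gives a probability measure $\mu$ on $N'$ with $\int Tf\,d\mu\ge\eps$ for all continuous $f$ between $\alpha$ and $\beta$. By Lusin's theorem, $g$ is continuous on a compact set whose complement has arbitrarily small measure for each $(p_i)_*\mu$. Replacing $\alpha$ and $\beta$ by $g$ on this set preserves their semicontinuity, so a continuous $f$ can be inserted between them. Then $\int Tf\,d\mu$ is arbitrarily close to $\int Tg\,d\mu\le0$, a contradiction. For the last assertion use two copies of $N'$.
\end{proof}

In particular, suppose that $|g-f_0|\le\rho$ with $f_0$ continuous, and that the restriction of $g$ to a closed set $D$ is continuous. Then we may require $|f-f_0|\le\rho$, and $f=g$ on $D$.

In the rest of this subsection, all intervals lie in $M$. Order the endpoints $a,b$ of each leaf lexicographically. They are Borel functions of an interior point of the leaf, and also of a pair of distinct points on it, because these functions have Borel graphs.

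\emph{Lengths.} A \emph{length} is a continuous symmetric function $\ell\ge0$ on aligned pairs such that $\ell(x,z)=\ell(x,y)+\ell(y,z)$ for $y\in[x,z]$. Suppose that a continuous symmetric $\lambda\ge0$ satisfies this identity with error at most $\delta$. We claim that there is a length within $4\delta$ of $\lambda$.

On each leaf put $m(y)=\max\{\lambda(a,y'):y'\in[a,y]\}$. Then $0\le m(y)-\lambda(a,y)\le\delta$. The function $|m(x)-m(z)|$, taken to be $0$ for $x=z$, is Borel, additive, and within $2\delta$ of $\lambda$. By Lemma~\ref{lem:soft} and symmetrization, there is a continuous symmetric $\lambda'\ge0$ within $2\delta$ of $\lambda$ whose error is at most $\delta/2$. Iteration proves the claim.

Given a nondegenerate interval, apply Lemma~\ref{lem:soft} to an additive function supported on its leaf, keeping the value $1$ on that interval. The claim then gives a length which is positive on the interval. A convergent sum of countably many such lengths is a length $\ell_0$ which is \emph{positive}, that is, nonzero on all nondegenerate intervals.

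\emph{Affine functions.} Let $\ell$ be a positive length. On the compact set of all $(x,y,z,t)$ with $y\in[x,z]$, $0\le t\le1$ and $t\ell(x,z)=\ell(x,y)$, put
\[
Tf=f(y)-(1-t)f(x)-tf(z).
\]
Call $f$ \emph{affine} if $Tf=0$. For a continuous $f$, the affine function $\hat f$ with the same values on $X$ is Borel, and $|\hat f-f|\le\|Tf\|$.

Let $g$ be affine and Borel, with continuous restriction to $A$, and let $f$ be continuous. Lemma~\ref{lem:soft} gives a continuous $f'$ with $f'=g$ on $A$, $\|f'-f\|\le\|g-f\|$, and $\|Tf'\|$ arbitrarily small. Repeat this with $\hat f'$ and $f'$ in place of $g$ and $f$, and so on. In the limit we obtain a continuous affine $f_1$ with
\begin{equation}\label{eq:aff}
f_1=g\text{ on }A,\qquad\|f_1-f\|\le\|g-f\|+\eps.
\end{equation}

\emph{Proof of (a).} The function $|f(x)-f(z)|$ is additive with error at most $2\delta$. Hence there is a positive length within $8\delta+\eps$ of it. For this length, $\|Tf\|\le10\delta+\eps$.

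Let $g$ be the affine function equal to $u$ on $X\cap A$ and to $f$ on $X\setminus A$. Its restriction to $A$ is continuous, since the diameters of the leaves in $A$ tend to zero. By \eqref{eq:aff} there is a continuous $f_1$ within $\rho+10\delta+2\eps$ of $f$, equal to $u$ on $X\cap A$, and strictly monotone or constant on each leaf. For later use we note the case $\rho=\delta=0$:
\begin{equation}\label{eq:strict}
\parbox{0.8\textwidth}{every monotone function is a uniform limit of continuous functions that are strictly monotone or constant on each leaf.}
\end{equation}

The Borel function $g_1$, equal to $u$ on $A$ and to $f_1$ elsewhere, satisfies
\begin{equation}\label{eq:order}
g_1(p)\le g_1(q)\quad\text{for all aligned $p,q$ with }f_1(p)\le f_1(q).
\end{equation}
These pairs form a compact set. So for any $\sigma>0$, Lemma~\ref{lem:soft} gives a $\sigma$-monotone extension $f_2$ of $u$ within $\rho+10\delta+2\eps$ of $f$. Repeat the whole argument with $(f_2,0,\sigma)$ in place of $(f,\rho,\delta)$, and so on, with rapidly decreasing errors. The limit is a monotone extension of $u$ within $\rho+10\delta+3\eps$ of $f$. Since $\eps$ is arbitrary, (a) follows.

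\emph{Proof of (b).} We use Lebesgue's device \cite{Leb} of removing local extrema. Put
\[
f^\vee(y)=\min_Q\max_Qf,\qquad f^\wedge(y)=\max_Q\min_Qf,\qquad\Lambda f=(f^\vee)^\wedge,
\]
where $Q$ runs over the continua joining $y$ to $A$. Both operations are nonexpansive and keep the values on $A$. They preserve continuity because $M$ is locally connected. If $f$ is nondecreasing along a leaf starting at $a$, then $f^\vee=\max\{f,f^\vee(a)\}$ on this leaf. A similar formula holds for $f^\wedge$, so monotonicity is preserved. The bounds by $c$ follow from $f^\wedge\le\Lambda f\le f^\vee$.

It remains to prove tameness. Let $c=\Lambda f(y)$. On a continuum that is optimal for $(f^\vee)^\wedge(y)$ we have $\Lambda f\ge c$. If $f^\vee(y)=c$, then $\Lambda f\le f^\vee\le c$ on a continuum that is optimal for $f^\vee(y)$. Otherwise, the component $U$ of $\{f^\vee>c\}$ containing $y$ misses $A$. Then $\Lambda f\le c$ on $\overline U$, and we continue as before from a boundary point of $U$. \qed

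\smallskip
The proof of (b) applies equally to a finite connected graph, with its edges in the role of the leaves.

\subsection{Proof of Lemma~\ref{lem:sub}}\label{sub:sub}

Let $\tau$ be the topology on $\Sp$ generated by the usual open sets and the interiors of the leaves. It induces the usual topology on each leaf. A $\tau$-arc with ends in $X$ is saturated, and so is a $\tau$-simple closed curve. Unless $\tau$ is mentioned, we use the usual topology.

An open set $W$ has $\LL$-convex complement if and only if every $y\in W$ lies on an interval $[y,a]\subseteq W$ with $a\in X$. This property passes to components. A connected open set with this property is called a \emph{cap}. The sets $\Sp\setminus\langle\{u,v\}\rangle$ are caps, and so are the components of $\{f<c\}$ if $f$ is monotone on $\Sp$. If an open set $U$ contains $[y,a]$, with $a\in X$, then so does $U\setminus\langle\Sp\setminus U\rangle$. Hence $[y,a]$ lies in a cap contained in $U$.

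The next lemma provides a topological counterpart of the paths in the one-skeleton studied in \cite{LR}.

\begin{lem}\label{lem:cap}
Any two points of a cap $W$ are joined by a $\tau$-arc in $W$.
\end{lem}

\begin{proof}
For $y$ interior to a leaf $e$, let $s(y)$ be its distance from the nearer endpoint of $e$, and send $y$ to $(y,s(y)\mathbf 1_e)\in\Sp\times\ell^1(\LL)$. Send $y\in X$ to $(y,0)$. By (E2), $s(y)\to0$ as $y$ tends to a point of $X$, so this map is a $\tau$-embedding. Its image is obtained from its closure by removing the points $(y,0)$ with $y\notin X$, which form an $F_\sigma$ set. Thus $\tau$ is completely metrizable.

We prove below that every cap is $\tau$-connected. Since the points of $X$ lie in arbitrarily small caps, $\tau$ is then locally connected. A connected, locally connected, completely metrizable space is arcwise connected \cite[\S50]{Kur}, and the lemma follows.

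Colour $W$ with two colours so that the colour classes are $\tau$-open. Every interval in $W$ is monochromatic. Let $S$ be the set of points of $W$ without a monochromatic neighbourhood. It is closed in $W$ and misses $X$. Put $W^c=\Sp\setminus W$ and $Z=\langle S\cup W^c\rangle$. The set $\Sp\setminus Z$ contains $W\cap X$, and the colouring is locally constant on it. So it suffices to show that this set is connected. We use \v Cech cohomology \cite[Chapter 6]{Spa}. By Alexander duality we need $\check H^1(Z)=0$, and we know that $\check H^1(W^c)=0$. Hence it suffices to prove $\check H^1(Z/W^c)=0$.

The set $Z$ is partitioned into the compact set
\[
R=\{y:[y,w]\subseteq Z\text{ for some }w\in W^c\}
\]
and the nonempty sets $Z\cap e$, where $e\subseteq W$ is a leaf. Each of the latter is an interval in the interior of $e$, with ends in $S$. By (E2) the associated equivalence relation is closed, so the quotient $Z^*$ is compact and metrizable.

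The space $R/W^c$ is contractible. Indeed, move each point along its leaf towards $W^c$, at unit speed with respect to $\ell_0$, until it reaches $W^c$. This homotopy is continuous by (E2) and the $\LL$-convexity of $W^c$. By the Vietoris--Begle theorem, $\check H^1(Z/W^c)=\check H^1(Z^*)$. It remains to show that $Z^*$ is totally disconnected.

Suppose not. Then $Z^*$ contains a nondegenerate continuum $Q$ avoiding the point $R$. We identify the points of $Q$ with the corresponding leaves. By (E2), the leaf depends upper semicontinuously on the point of $Q$, and hence it is Hausdorff continuous at some $e_0\in Q$ \cite[\S43]{Kur}. By the Schoenflies theorem, choose plane coordinates in which $e_0=[-3,3]\times\{0\}$ and $Z\cap e_0$ lies in the strip $|x_1|<1$. Replace $Q$ by a small nondegenerate subcontinuum containing $e_0$. Then each $e\in Q$ has the following properties:
\begin{itemize}
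\item it has the colour of $e_0$, since its endpoints are close to those of $e_0$;
\item it has a parametrization within $1/4$ of $t\mapsto(t,0)$, $|t|\le3$ (use $\ell_0$);
\item $Z\cap e$ lies in the strip $|x_1|<1$.
\end{itemize}
Thus $e$ has a unique subarc $\gamma_e$ crossing the strip $|x_1|<2$, and $\gamma_e$ contains all points of $e$ with $|x_1|<1$. These crossings are disjoint, so they are ordered from bottom to top. Choose three of them, and a point $y_0\in S$ on the middle one.

Let $y$ be close to $y_0$, and suppose that $y$ lies on no $\gamma_e$. If $e_n\to e$ in $Q$, then every limit of the $\gamma_{e_n}$ is a subarc of $e$ which differs from $\gamma_e$ only in $1\le|x_1|\le2$. So the side of $\gamma_e$ on which $y$ lies is a locally constant function of $e\in Q$. It takes both values, which is impossible. Hence the leaves of $Q$ cover a neighbourhood of $y_0$. This neighbourhood is monochromatic, contrary to $y_0\in S$.
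\end{proof}

We record three facts about $\tau$-arcs.

\smallskip
(P1) \emph{Points $p,q$ that are not aligned are separated by a $\tau$-simple closed curve.}

Each point of the cap $W=\Sp\setminus\{p,q\}$ lies in a cap contained in an open disc in $W$. Cover an essential loop of $W$ by finitely many such caps, and replace its pieces by $\tau$-arcs. The result is an essential $\tau$-loop. Its image is a locally connected continuum separating $p$ from $q$, so it contains a simple closed curve that separates them \cite[\S61]{Kur}.

\smallskip
(P2) \emph{Let $f$ be monotone and tame on a face $F$, and let $a\in X\cap F$ and $\sigma>0$. Then a $\tau$-arc in $F$, possibly a single point, joins $a$ to $X\cap\partial F$ within $\{f<f(a)+\sigma\}$.}

By Lemma~\ref{lem:ext}, extend $f$ to a monotone function on $\Sp$. The component of $\{f<f(a)+\sigma\}$ containing $a$ is a cap, and it meets $\partial F$. Follow a $\tau$-arc in it from $a$ to its first point on $\partial F$. This point lies in $X$, because $\partial F$ is saturated.

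\smallskip
(P3) \emph{Let $L$ be a graph. Let $\gamma$ be a $\tau$-arc with ends in $L\cup X$, or a $\tau$-simple closed curve. Then there are paths $\gamma'$ arbitrarily uniformly close to $\gamma$, with the same ends, such that $L\cup\gamma'$ is a graph.}

The components of $\gamma\setminus L$ have their ends in $X$, and their diameters tend to zero. Keep finitely many of them, and replace the others by short arcs in $L$. We refer to the passage from $L$ to $L\cup\gamma'$ as \emph{adding} $\gamma$.

\smallskip
Note also that a continuum whose points are pairwise aligned is an interval. Indeed, if it contains an interior point of a leaf, then it lies in that leaf. Otherwise it has at most four points, since $K_5$ is not planar.

\emph{Existence of a polyhedral graph.} By (P1) there is a saturated cycle. It contains two points that are not aligned. A $\tau$-curve separating them supplies an arc which turns the cycle into a theta graph, with branch points $u,v\in X$. At least two of its three open arcs lie in the cap $\Sp\setminus\langle\{u,v\}\rangle$. A $\tau$-arc joining them in this cap contains an arc that completes a subdivision of $K_4$.

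We now construct $H$ in five steps. It suffices to prove (i) and (ii) with $C\eps$ in place of $\eps$. Call an edge \emph{short} if it is a leaf, or if $f_F$ oscillates by less than $\eps$ on it for each face $F$ containing it. Every graph containing $G$ can be subdivided into a simple graph with short edges.

\emph{Step 1: fineness.} Let $\rho>0$. By (P1), (P3) and compactness, we can add finitely many curves to $L$ so that every pair at distance at least $\rho$ from $E$ is separated by a cycle. Delete the edges that lie on no cycle, and call the result $L_1$. As $\rho\to0$, any limit of faces of polyhedral graphs containing $L_1$ consists of pairwise aligned points, and so it is an interval. Hence, for small $\rho$, every polyhedral graph containing $L_1$ is $\eps$-fine.

Subdivide $L_1$ into a simple graph with short edges. Let $\mathcal A$ be the finite set of arcs formed by two adjacent edges of $L_1$. No such arc lies in a leaf.

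\emph{Step 2: connectivity.} Let $u,v\in\Sp$. Each arc of $\mathcal A$ has a point in the cap $\Sp\setminus\langle\{u,v\}\rangle$. Join these points by $\tau$-arcs in this cap. The arcs, and all sufficiently close paths, avoid fixed neighbourhoods of $u$ and $v$. By compactness, adding finitely many arcs gives a graph $L_2$ with the following property, which passes to all larger graphs:
\begin{equation}\label{eq:conn}
\text{for all $u,v$, some component of $L_2\setminus\{u,v\}$ meets every arc of $\mathcal A$.}
\end{equation}

\emph{Step 3: almost monotone paths.} Subdivide $L_2$ into short edges. Let $v$ be a vertex interior to a face $F$ of $G$, and write $f=f_F$. Follow the arc given by (P2), with $\sigma=\eps$, from $v$ until it reaches $\partial F$ or the first point of $X$ at which $f\le f(v)-\eps$. In the second case start again from that point. After finitely many steps we reach $\partial F$, by a path along which $f$ never rises by more than $2\eps$. Do the same for $-f$. Together we get a path through $v$, with both ends on $\partial F$, along which $f$ is $4\eps$-monotone.

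Add the arcs of all these paths, applying (P3) to the part of the current graph that lies in $F$. Call the result $L_3$. Every $y\in L_3\cap F$ lies on one of the approximating paths or on a short edge of $L_2$. Hence $y$ is joined to $\partial F$ in $L_3\cap F$ by a path on which $f\le f(y)+C\eps$, and by one on which $f\ge f(y)-C\eps$.

\emph{Step 4: weights.} Subdivide $L_3$ into short edges. Interpolate the values of $f$ at the vertices of $L_3\cap F$ monotonically along the edges, and apply $\Lambda$ on this graph, relative to $\partial F$. By Step 3 we obtain a tame function $\chi_0$ within $C\eps$ of $f$.

Contract the edges whose ends have the same value of $\chi_0$. A contracted class with no vertex on $\partial F$ has a strictly lower and a strictly higher neighbour. So every remaining edge lies on a strictly increasing path between two classes meeting $\partial F$. Choose such a path for each edge, and add up the unit flows along these paths. Give each edge the weight equal to its flow divided by the increment of $\chi_0$. Then $\chi_0$ is harmonic at the classes missing $\partial F$.

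Let the contracted edges have a common weight tending to infinity. The harmonic extensions of $f|_{\partial F}$ minimize the Dirichlet energy, so they converge to $\chi_0$. We thus find positive weights for which the harmonic extension $\chi$ is within $C\eps$ of $f$.

\emph{Step 5: pruning.} Let $H_0$ be a maximal polyhedral graph with $G\subseteq H_0\subseteq L_3$; points of degree two are not counted as its vertices. The components of $L_3\setminus H_0$ are called bridges. Two standard operations preserve $3$-connectedness (cf.\ \cite{BG}): joining two points that do not lie on a common edge, and joining a new vertex to three old vertices. By maximality, all attachment points of a bridge lie on one edge of $H_0$.

Discard the bridges attached only at a single vertex of $H_0$. By \eqref{eq:conn} their closures contain no cycle of $L_1$, so they miss $L_1$. They do not affect harmonicity.

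For an edge $e$ of $H_0$ with ends $a,b$, let $Z_e$ be the union of $e$ and the remaining bridges all of whose attachment points lie on $e$. Then $Z_e\setminus\{a,b\}$ is a union of components of $L_3\setminus\{a,b\}$, and it misses some arc of $\mathcal A$ lying in $G$. By \eqref{eq:conn}, $Z_e$ contains no arc of $\mathcal A$, and in particular no cycle of $L_1$. Since $L_1$ is a union of cycles, there are two cases.
\begin{itemize}
\item $L_1$ meets $Z_e\setminus\{a,b\}$ in the interior of a single arc from $a$ to $b$. This arc consists of at most one whole short edge and at most two proper parts of short edges. The latter edges are not leaves, since $a,b\in X$. Replace $e$ by this arc. For $e\subseteq G$ this changes nothing.
\item $L_1$ misses $Z_e\setminus\{a,b\}$. Then $\chi$ is harmonic at all vertices of $Z_e\setminus\{a,b\}$. Replace $e$ by a path from $a$ to $b$ in $Z_e$ along which $\chi$ is monotone.
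\end{itemize}
The resulting graph $H$ is isomorphic to $H_0$, contains $L_1$, and satisfies (i). If $e\not\subseteq G$, then $Z_e$ lies in the two faces of $H_0$ adjacent to $e$, and so in one face of $G$. Give the new edge the weight equal to the effective conductance of $Z_e$ between $a$ and $b$. Then $\chi$ remains harmonic, which proves (ii). \qed

\subsection{Proof of Lemma~\ref{lem:real}}\label{sub:real}

Consider a symmetric matrix $N$ indexed by the vertices of a $3$-connected planar graph. Suppose that $N_{ij}<0$ on edges, that $N_{ij}=0$ for all other $i\ne j$, and that $N$ has corank $3$ and exactly one negative eigenvalue. Let $v_i\in\R^3$ be vectors whose three coordinates form a basis of $\ker N$. We call $N$ \emph{admissible} if, moreover, no nonzero quadratic form on $\R^3$ vanishes on the span of $v_i,v_j$ for every edge $ij$. (This is the strong Arnold property.) We use two results of Lov\'asz \cite{Lov}; see also \cite{LS} and \cite{Iz}.
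\begin{itemize}
\item[(L1)] Let a polytope have vertices $v_i$, facet planes $n_F\cdot p=1$, and the origin in its interior. For an edge $ij$ with adjacent facets $F,F'$ in the appropriate order,
\begin{equation}\label{eq:dual}
n_F-n_{F'}=m_{ij}\,v_i\times v_j,\qquad m_{ij}>0.
\end{equation}
There is an admissible matrix with $N_{ij}=-m_{ij}$ on edges and $\sum_jN_{ij}v_j=0$.
\item[(L2)] For every admissible matrix, suitable positive multiples of the $v_i$ are the vertices of a polytope with the given graph and with the origin in its interior.
\end{itemize}

The following perturbation is modelled on the proof of minor monotonicity in \cite{CdV}. Put the origin inside $P$, and write the quadratic form of the matrix in (L1) as $\sum m_{ij}(f_i-f_j)^2-\sum d_if_i^2$. An edge $e$ of $H$ inside the edge $ij$ of $G$ is mapped by $h$ onto a fraction $\lambda_e$ of the segment $v_iv_j$. Let $w_e$ be the given weights, and let $\Delta_ef$ be the increment of $f$ along $e$. On $\R^{V(H)}$ consider the form
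\[
Q_t(f)=\sum_{ij}\sum_{e\subseteq ij}\frac{m_{ij}}{\lambda_e}(\Delta_ef)^2-\sum_{i\in V(G)}d_if_i^2+t\sum_{e\not\subseteq G}w_e(\Delta_ef)^2,\qquad t>0.
\]
It is positive definite on the functions vanishing on $V(G)$. Minimize first over the values at the vertices off $G$, and then over those at the vertices subdividing $G$. The resulting form on $\R^{V(G)}$ depends smoothly on $(t,m,d)$, also at $t=0$, where it is the form we started with.

Near $N$, the symmetric matrices of corank $3$ form a manifold, whose tangent space at $N$ consists of the forms vanishing on $\ker N$. The strong Arnold property says that variations of $(m,d)$ are transversal to this manifold. By the implicit function theorem, we can choose $m(t)\to m$ and $d(t)\to d$ so that the reduced form has corank $3$. For small $t$ it has exactly one negative eigenvalue. The form $Q_t$ then has the same corank and the same number of negative eigenvalues.

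The kernel of $Q_t$ gives vectors $v^t_i$, $i\in V(H)$, which can be chosen to converge to $\zeta(i)$. The strong Arnold property holds for small $t$, since a limit of normalized forms violating it would violate it for $P$. By (L2), the $v^t_i$ span the cones over the facets of a polytope with graph $H$.

Let $m_{ij}^t$ be the edge coefficients of $Q_t$. Since $\sum_jm^t_{ij}\,v_i^t\times v_j^t=0$, rule \eqref{eq:dual} defines vectors $n^t_{F'}$ for the faces $F'$ of $H$, up to a common translation. We can normalize them so that $n^t_{F'}\to n_F$ whenever $F'\subseteq F$. Let $g_t(p)=n^t_{F'}\cdot p$ on the cone of $F'$. This function is continuous. It is either strictly convex across all walls between cones, or strictly concave across all of them. The second case is impossible, because $g_t(v_i^t)\to1$ and the $v_i^t$ positively span $\R^3$. Hence $\{g_t\le1\}$ is a polytope with graph $H$, and its vertices $v_i^t/g_t(v_i^t)$ converge to $\zeta(i)$. \qed

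\subsection{Proof of parts (a) and (b) of Lemma~\ref{lem:main}}\label{sub:ab}

The graph $K_4$ found in Subsection~\ref{sub:sub} and a tetrahedron give a model. Indeed, for any $h$ and $\xi_F$, the functions $\varphi_F$ are supplied by Lemma~\ref{lem:ext}(a) with $f=0$, followed by $\Lambda$. We show next that models can be refined.

\begin{lem}\label{lem:refine}
For every model $\Sigma$ and $\eps>0$ there is an $\eps$-fine model $\Sigma'$ with $G'\supseteq G$ and the following property. If a face $F'$ of $G'$ lies in the face $F$ of $G$, then $\xi_{F'}=\xi_F$, $|\varphi_{F'}-\varphi_F|<\eps$, the facet $P'_{F'}$ lies in the $\eps$-neighbourhood of $P_F$, and $\area P'_{F'}\le\frac23\area P_F$.
\end{lem}

\begin{proof}
Let $\sigma>0$ be small. Apply Lemma~\ref{lem:sub} with $f_F=\varphi_F$, $L=G$ and a tolerance not exceeding $\sigma$. Let $\zeta$ be as in Lemma~\ref{lem:real}. Fix a face $F$ of $G$, and put $\chi=\xi_F\cdot\zeta$ on the vertices in $F$. Then $|\chi-\varphi_F|\le\sigma$.

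For a face $F'\subseteq F$ of $H$, let $\zeta(F')\subseteq P_F$ be the convex hull of the images of its vertices. Passing to the limit in Lemma~\ref{lem:real}, we see that these polygons do not overlap, for any choice of weights. We also see that there are vertices $l,r$ of $F'$ such that $\chi$ is nondecreasing along both paths from $l$ to $r$ in $\partial F'$.

The vertices of $F'$ on $\partial F$ belong to the closed set $X\cap\partial F$, which meets an interval at most in its ends. On an interval, $\varphi_F$ takes its extreme values at the ends. So if $H$ is fine enough, these vertices split into two possibly empty sets $D_-,D_+$ such that
\[
\diam h(D_\pm)<\sigma,\qquad\chi\le\chi(l)+3\sigma\text{ on }D_-,\qquad\chi\ge\chi(r)-3\sigma\text{ on }D_+.
\]

Suppose that $\area\zeta(F')>\frac12\area P_F$ for some $F'$. We correct the weights in $F$. If $D_-\neq\emptyset$, join a vertex of $D_-$ to $l$ along $\partial F'$, with $\chi$ nonincreasing. Otherwise use harmonicity to join $\partial F$ to $l$ by a path which meets $\partial F$ only at its start, and along which $\chi$ is nondecreasing. Join $r$ to $\partial F$ in the symmetric way. Inserting the two paths from $l$ to $r$, we obtain two walks from $\partial F$ to $\partial F$. The total decrease of $\chi$ along each of them is at most $6\sigma$.

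For each step $s$ of these walks put $\rho_s=|\Delta_s\chi|+\eta$, where $\eta>0$ is so small that $\sum_s|\Delta_s\chi-\rho_s|\le25\sigma$. For $t\ge0$, add $t/\rho_s$ to the weight of the edge of $s$, for every $s$. Denote the new harmonic functions by $\zeta_t$ and $\chi_t$. Let $U$ be the potential of the unit current from an interior vertex $y$ to $\partial F$ in the new network, with $U=0$ on $\partial F$. Green's identity and $\sum_s\Delta_sU=0$ give
\[
\chi_t(y)-\chi(y)=-\sum_s\frac t{\rho_s}\,\Delta_sU\,\Delta_s\chi=-\sum_s\frac t{\rho_s}\,\Delta_sU\,(\Delta_s\chi-\rho_s).
\]
No edge carries more than a unit of current, so $t|\Delta_sU|/\rho_s\le1$. Thus $|\chi_t-\chi|\le25\sigma$ for all $t$.

As $t\to\infty$, the maximum principle shows that the values of $\zeta_t$ on the walks approach the convex hull of its values at their vertices on $\partial F$. The latter values lie in two sets of diameter less than $\sigma$. If $\sigma$ is small, this convex hull has area less than $\frac12\area P_F$. Hence $\area\zeta_t(F')=\frac12\area P_F$ for some $t$. For this $t$, every polygon in $P_F$ has area at most $\frac12\area P_F$.

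Do this in each face $F$, put $G'=H$, and take $P'$ from Lemma~\ref{lem:real}. On an edge of $H$ contained in $G$, let $h'$ be $h$ followed by the affine map onto the corresponding edge of $P'$. On any other edge, property (i) of Lemma~\ref{lem:sub} lets us choose the homeomorphism $h'$ so that $|\xi_F\cdot h'-\varphi_F|\le C\sigma$. This estimate then holds on all of $H\cap F$.

The restriction of $\varphi_F$ to a face $F'\subseteq F$ is tame. By Lemma~\ref{lem:ext}, $\xi_F\cdot h'$ extends from $\partial F'$ to a monotone, tame function $\varphi_{F'}$ within $C\sigma$ of $\varphi_F$. If $\sigma$ is small and the vertices of $P'$ are close enough to their prescribed positions, all assertions hold.
\end{proof}

As $\eps\to0$ in Lemma~\ref{lem:refine}, the set $\Gamma'$ lies in arbitrarily small neighbourhoods of $\Gamma$. This proves (b).

To prove (a), let $\sigma>0$. Apply Lemma~\ref{lem:refine} $k$ times with $\eps=\sigma/k$, where $k$ is so large that all final facets have area at most $\sigma^2/2$. If the width of a final facet in the direction $\xi_{F'}$ is at least $\sigma$, then its sections $\Gamma'_{F'}(y)$ have length at most $\sigma$. Otherwise, replace $\xi_{F'}$ by the direction of a diameter of the facet, and choose any corresponding $\varphi_{F'}$. Again the sections have length at most $\sigma$. In both cases, for $y\in F'\subseteq F$ and $p\in\Gamma'_{F'}(y)$,
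\[
\operatorname{dist}(p,P_F)\le\sigma,\qquad|\xi_F\cdot p-\varphi_F(y)|\le2\sigma.
\]
Moreover $\diam\Gamma'(y)\le2\sigma$ for all $y$, since all sections over a point $y\in G'$ contain $h'(y)$. By compactness, $\Gamma'$ is $\eps$-subordinate to $\Sigma$ if $\sigma$ is small.

The same is then true of a small compact neighbourhood $N_1$ of $\Gamma'$, and we may assume that the fibres of $N_1$ have diameter at most $3\sigma$. Iterating, we obtain compact sets $N_1\supseteq N_2\supseteq\cdots$. Each is a neighbourhood of the set $\Gamma$ of a model, and the diameters of their fibres tend to zero uniformly. Their intersection is a continuous map $\Phi\in\MM$, and it is $\eps$-subordinate to $\Sigma$. \qed

\subsection{Proof of part (c) of Lemma~\ref{lem:main}}\label{sub:c}

Let $\mathcal C\subseteq E$ be compact. A map $\Phi$ \emph{separates} $\mathcal C$ if $\Phi(x)\ne\Phi(z)$ for all $(x,z)\in\mathcal C$. This is an open condition. A model \emph{separates} $\mathcal C$ if $\varphi_F(x)\ne\varphi_F(z)$ whenever $(x,z)\in\mathcal C$ and $[x,z]\subseteq F$. Every map that is $\eps$-subordinate to such a model, with $\eps$ small, separates $\mathcal C$. By (a), in order to approximate $\Phi$ by maps in $\MM$ that separate $\mathcal C$, it suffices to find separating models $\Sigma$ with $d(\Phi,\Sigma)$ arbitrarily small.

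\smallskip
\emph{Step 1: for a residual set of $\Phi\in\MM$, the restriction to each leaf is injective or constant.}

Let $V_1,V_2,V_3$ be closed discs from a fixed countable base, with $\langle V_1\rangle\cap\langle V_2\rangle=\emptyset$. Put $\mathcal T=B\cap(V_1\times V_2\times V_3)$ and $\mathcal C=\{(x,z):(x,z,w)\in\mathcal T\}$. Let $\mathcal U$ be the open set of those $\Phi\in\MM$ for which $\conv\Phi(V_1\cup V_2)$ and $\conv\Phi(V_3)$ are disjoint. By \eqref{eq:straight}, a map that is neither injective nor constant on some leaf lies in $\mathcal U$ and fails to separate $\mathcal C$, for some choice of the discs. So it suffices to show that the maps separating $\mathcal C$ are dense in $\mathcal U$.

Let $\Phi\in\mathcal U$. Take a model with $d(\Phi,\Sigma)$ so small that $\conv\Gamma(V_1\cup V_2)$ and $\conv\Gamma(V_3)$ are disjoint. Let $F$ be a face containing $[x,w]$ for some triple of $\mathcal T$, and consider only such triples. We make an arbitrarily small change of $\varphi=\varphi_F$, keeping its boundary values, after which $\varphi(x)\ne\varphi(z)$ for all these triples.

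If $\varphi(y)$ lies between $\varphi(y_1)$ and $\varphi(y_2)$, then $\Gamma_F(y)$ meets $\conv(\Gamma_F(y_1)\cup\Gamma_F(y_2))$. Hence the values of $\varphi$ on $F\cap(V_1\cup V_2)$ and on $F\cap V_3$ have disjoint convex hulls. Changing the signs of $\xi_F$ and $\varphi$ if necessary, we find $c$ and $c_0>0$ with
\[
\varphi\le c-2c_0\text{ on }F\cap(V_1\cup V_2),\qquad\varphi\ge c+2c_0\text{ on }F\cap V_3.
\]
So $\varphi$ is nondecreasing from $x$ to $w$ along the leaf of each triple. It is strictly increasing if this leaf lies in $\partial F$. By compactness there is $\kappa>0$ such that the compact set $\mathcal T'$ of triples with $\varphi(z)-\varphi(x)\le\kappa$ involves no leaf in $\partial F$. For changes of $\varphi$ smaller than $\kappa/2$, we only need to consider $\mathcal T'$.

Choose a small $\eta>0$, and then a much smaller $\sigma>0$. By \eqref{eq:strict}, take $f_1$ within $\sigma$ of $\varphi$ that is strictly monotone or constant on each leaf. Put
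\[
R=\{f_1\le c\}\cap\bigcup_{(x,z,w)\in\mathcal T'}[z,w].
\]
This set is compact and misses $X\cup\partial F$. On a leaf that it meets, it is an interval which ends where $f_1=c$. This interval comes after all points of $V_1$ on the leaf, because $\langle V_1\rangle\cap\langle V_2\rangle=\emptyset$.

For a triple of $\mathcal T'$, follow its leaf from $x$ down to its endpoint $a$, and continue along the arc given by (P2). This path misses $R$. Indeed, the arc is saturated, so if it met $R$, it would contain a point of $V_3$, where $\varphi>c$. Attach to the path a small closed connected neighbourhood of $x$ in $F$. Finitely many of the resulting continua form a compact set $D$, disjoint from $R$, with the following property: for every triple of $\mathcal T'$, a continuum in $D\cap\{\varphi\le\varphi(x)+2\sigma\}$ joins $x$ to $\partial F$.

Let $g_1=f_1+\eta(c-f_1)$ on $R$, and $g_1=f_1$ elsewhere. This function satisfies \eqref{eq:order}, and its restriction to $R\cup D\cup\partial F$ is continuous. Lemma~\ref{lem:soft} gives a $\sigma$-monotone $f$ which equals $g_1$ on this set and satisfies $|f-f_1|\le\eta\|c-f_1\|$. By Lemma~\ref{lem:ext}(a), there is a monotone $f'$ within $C\sigma$ of $f$ that equals $\varphi$ on $\partial F$. Put $\varphi'=\Lambda f'$. Then $\varphi'\to\varphi$ uniformly as $\eta,\sigma\to0$.

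Consider a triple of $\mathcal T'$. The continuum in $D$ shows that $\varphi'(x)\le\varphi(x)+C\sigma$. On the other hand, $z$ is joined to $\partial F$ by $[z,w]$ together with a continuum on which $\varphi\ge\varphi(w)$. On the part of this union in $R$, we have $f\ge g_1(z)\ge\varphi(z)+\eta c_0-\sigma$. On the rest, $f_1>c$, and the same bound holds if $\eta$ is small. Therefore
\[
\varphi'(z)\ge\varphi(z)+\eta c_0-C\sigma>\varphi'(x).
\]
This completes Step 1.

\smallskip
\emph{Step 2: for a residual set of $\Phi\in\MM$, the restriction to each leaf is nonconstant.}

Let $\mathcal P$ be the set of monotone functions $\psi:\Sp\to[-4,4]$ such that $\{\psi\le c\}$ and $\{\psi\ge c\}$ are connected and have interior points whenever $|c|\le4$. For each leaf $e$, some $\psi\in\mathcal P$ takes the values $-4$ and $4$ at its endpoints. Indeed, extend a homeomorphism $e\to[-5,5]$ by Lemma~\ref{lem:ext}, apply $\Lambda$ relative to $e$, and truncate. Since $\mathcal P$ is separable, it suffices to fix $\psi\in\mathcal P$ and to show that the maps separating
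\[
\mathcal C=\{(x,z)\in E:\psi(x)\le-3,\ \psi(z)\ge3\}
\]
are dense in $\MM$. Note that $\psi$ is tame on each face of a sufficiently fine graph.

Let $\Phi$ have the property of Step 1, and let $\eps>0$. Call a face $F$ of a model \emph{large} if $\diam P_F>\eps$, and \emph{small} otherwise. If $\Sigma$ is fine enough and $d(\Phi,\Sigma)$ is small enough, then $\varphi_F(x)\ne\varphi_F(z)$ for every large face $F$ and every $(x,z)\in\mathcal C$ with $[x,z]\subseteq F$. For otherwise, in the limit we would get an interval on which $\Phi$ is neither constant nor injective. By (b), fix such a model with $d(\Phi,\Sigma)<\eps$.

The sets $\{\psi<0\}$ and $\{\psi>0\}$ are caps. By Lemma~\ref{lem:cap} and (P3), we can enlarge $G$ by finitely many arcs with ends on $G$ to a graph $L$ with the following property: $G\cap\{\psi\le-1\}$ lies in one component of $L\cap\{\psi<0\}$, and $G\cap\{\psi\ge1\}$ lies in one component of $L\cap\{\psi>0\}$.

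Apply Lemma~\ref{lem:sub} to $L$ with a small tolerance $\sigma$, taking $f_F=\varphi_F$ on large faces and $f_F=\psi$ on small faces. Realize $H$ by Lemma~\ref{lem:real}. On $G$ and in the large faces, define $h'$, $\xi_{F'}$ and $\varphi_{F'}$ as at the end of the proof of Lemma~\ref{lem:refine}. For small $\sigma$, the pairs of $\mathcal C$ remain separated there. Choose $h'$ arbitrarily on the remaining edges. It remains to define $\xi_{F'}$ and $\varphi_{F'}$ for a face $F'$ of $H$ inside a small face $F$.

Put $A_-=\partial F'\cap\{\psi\le-2\}$ and $A_+=\partial F'\cap\{\psi\ge2\}$. From a point of $A_-$, go to the end of its edge at which $\psi$ is smaller. Then follow a path to $\partial F$ along which the harmonic function is nonincreasing. By (i) and (ii), $\psi\le-2+C\sigma\le-1$ on the way. Hence $A_-$ lies in a connected subset of $H\cap\{\psi<0\}$. Similarly, $A_+$ lies in a connected subset of $H\cap\{\psi>0\}$.

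By planarity, two points of $A_-$ cannot alternate with two points of $A_+$ on $\partial F'$. By (i), no point of one set lies between two points of the other on a single edge. So $h'(A_-)$ and $h'(A_+)$, which lie on the boundary of a convex polygon, have disjoint convex hulls. Choose $\xi_{F'}$ and $c$ so that $\xi_{F'}\cdot h'-c$ is negative on $A_-$ and positive on $A_+$.

Let $\theta$ be $\psi/3$ truncated to $[-1,1]$. For small $s>0$, the function $u=s(\xi_{F'}\cdot h'-c)$ satisfies $|u-\theta|<1$ on $\partial F'$. By Lemma~\ref{lem:ext}(a) with $\delta=0$, it has a monotone extension $f$ to $F'$ with $|f-\theta|<1$. Thus $f<0$ where $\psi\le-3$, and $f>0$ where $\psi\ge3$. Since $\psi$ is tame on $F'$, the same holds for $\Lambda f$. Put $\varphi_{F'}=c+(\Lambda f)/s$.

The model $\Sigma'$ obtained in this way separates $\mathcal C$. The facets of the small faces have diameter at most $\eps$, so $d(\Phi,\Sigma')<3\eps$ if the approximations are close enough. This completes Step 2. Steps 1 and 2 together prove (c). \qed

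\section{Summary and related questions}\label{sec:summary}

\subsection{Countable graphs}

Condition (E2) holds automatically for finite families, and for sequences of arcs whose diameters tend to zero. Hence every drawing of a countable simple graph on $\Sp$, without crossings and with edge diameters tending to zero, is topologically the family of edges of a convex body. Neither local finiteness nor any condition on the accumulation points is needed. For a finite triangulation, taking the convex hull of the vertices recovers Steinitz's theorem for simplicial polytopes.

\subsection{Dense sets}

If $Y$ is dense, then the edge system in Theorem~\ref{thm:klee} is determined by $Y$. Indeed, in this case $Y=X$. Suppose that a continuum $S\subseteq\Sp\setminus X$ meets two leaves. The argument at the end of the proof of Lemma~\ref{lem:cap}, applied to $Z=\langle S\rangle$, gives a nonempty open set covered by interiors of leaves. This contradicts density. So the interiors of the leaves are the path components of $\Sp\setminus Y$.

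Thus a dense set $Y$ is topologically a set of extreme points if and only if the path components of its complement are the interiors of the arcs of an edge system.

\subsection{Concluding remarks}

Theorems \ref{thm:edges} and \ref{thm:klee} show that convexity imposes only the evident topological restrictions on the edges and extreme points of a three-dimensional body. Our construction does not prescribe two-dimensional faces. It would be interesting to characterize the partitions of $\Sp$ into points, open arcs and open discs that arise from all faces of a convex body. Our arguments depend on planarity, and they leave Klee's problem in dimensions $d\ge4$ open.

\end{document}
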